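\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,stmaryrd}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lem]{Definition}
\newtheorem{remark}[lem]{Remark}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\cInd}{\operatorname{c-Ind}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\ad}{\operatorname{ad}}
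\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\no}{\mathrm{no}}
\newcommand{\tf}{\mathrm{tf}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sR}{\mathscr{R}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\hT}{\mathsf{T}}
\newcommand{\hF}{\mathsf{F}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\br}[1]{\llbracket #1\rrbracket}
\newcommand{\ctens}{\mathbin{\widehat{\otimes}}}
\newenvironment{mat}{\left(\begin{smallmatrix}}{\end{smallmatrix}\right)}

\begin{document}

\title[A $p$-adic Shimura correspondence]{A $p$-adic Shimura correspondence for the $n$-fold covers of $\GL_2(\bQ_p)$}
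\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p\geq 5$ and let $n>1$ be any divisor of $p-1$. We prove that a block of the $n$-fold metaplectic cover of $\GL_2(\bQ_p)$ consisting of two distinct principal series is equivalent to a block of $\GL_2(\bQ_p)$, and that its center is canonically a Galois deformation ring. For a given central character, this covers all but finitely many blocks. The non-ordinary irreducible genuine Banach space representations in such a block are thereby parametrized by two-dimensional Galois representations, in a way that interpolates the classical Shimura correspondence at crystalline points. The proof is global, but does not require Galois representations for torsion classes on the covering group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The $p$-adic Langlands correspondence and the Shimura correspondence}
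The $p$-adic local Langlands correspondence matches two-dimensional $p$-adic representations of $\sG_{\bQ_p}=\operatorname{Gal}(\ol{\bQ}_p/\bQ_p)$ with admissible unitary Banach space representations of $G=\GL_2(\bQ_p)$. Berger and Breuil \cite{BB} treated crystalline representations, which correspond to completions of locally algebraic principal series, and Colmez \cite{Col2} gave the general construction. Pa\v{s}k\={u}nas \cite{Pas13} described the blocks of the category of $p$-power torsion representations of $G$ and identified their centers with Galois pseudodeformation rings. This is what shows that the correspondence is exhaustive; see also \cite{CDP}, and \cite{DEG2} for a categorical version. Another construction, by Taylor--Wiles patching, was given in \cite{CEGGPS}.

For each $n$ dividing $p-1$, the Hilbert symbol defines a central extension $\wt{G}$ of $G$ by $\mu_n$. Its complex representations are related to those of $G$ by the Shimura correspondence. This was discovered for $n=2$ in \cite{Shi} and established for all $n$, locally and globally, by Flicker \cite{Fli}.

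\subsection{Motivation and goal}
One would like to know whether the local Shimura correspondence has a $p$-adic counterpart, so that genuine Banach space representations of $\wt{G}$ have two-dimensional Galois parameters.

The closest earlier work concerns double covers in characteristic $p$. Peskin \cite{Pes} and Kozio\l--Peskin \cite{KoP} classified the irreducible admissible representations of metaplectic symplectic groups in terms of supersingular ones. Witthaus \cite{Wit1} gave a full classification for the double cover of $G$. In \cite{Wit2} he extended Colmez's functor to this group by restricting to the mirabolic subgroup, and showed that it takes supersingular representations to four-dimensional Galois representations. On the global side, Hill and Loeffler \cite{HL} constructed completed cohomology and eigenvarieties for covering groups. For $n>2$ we know of no description of a block of $\wt{G}$, and of no parametrization of its Banach space representations by two-dimensional Galois representations.

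Our goal is to construct the correspondence for every $n$. There is a basic obstacle when $n>2$. A global $n$-fold cover only exists over a field containing $\mu_n$, and such a field is totally complex. So there are neither definite inner forms nor Shimura varieties, classical points cannot be expected to be dense in completed cohomology, and Galois representations for torsion classes are not available. The method of \cite{CEGGPS} therefore does not apply.

\subsection{Results}\label{sec:results}
Let $p\geq5$ and let $n>1$ divide $p-1$. Let $k$ be a sufficiently large finite field of characteristic $p$, put $\cO=W(k)$ and $L=\cO[1/p]$, and fix a faithful character $\iota\colon\mu_n\to\cO^\times$. Write $\varepsilon$ for the cyclotomic character and $\omega$ for its reduction. Fix smooth characters
\[
\bar\delta_1\neq\bar\delta_2\colon \bQ_p^\times/\mu_n\to k^\times
\]
and a lift $\psi=\varepsilon^{nw}\psi_0$ of $\bar\delta_1\bar\delta_2$, where $w\in\bZ$ and $\psi_0$ is unramified of order prime to $p$. (Any other lift reduces to this one by twisting.) The center of $\wt{G}$ is $\mu_n\times\bQ_p^{\times n}$. We let it act through $\iota\boxtimes\zeta$, where $\zeta(z^n)=(\psi\varepsilon^{-n})(z)$.

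Let $\tau_1$ be the irreducible genuine $k$-representation of the metaplectic torus on which $\diag(t_1^n,t_2^n)$ acts by $\bar\delta_1(t_1)(\bar\delta_2\omega^{-n})(t_2)$. Define $\tau_2$ by interchanging $\bar\delta_1$ and $\bar\delta_2$, and put $\pi_i=\Ind_{\wt{B}}^{\wt{G}}\tau_i$. We show that $\mathfrak{B}=\{\pi_1,\pi_2\}$ is a block of the category of locally admissible representations. Let $E$ be its center and let $Q_1$ be the Pontryagin dual of an injective envelope of $\pi_1$. If $L'/L$ is finite with ring of integers $\cO'$, then a homomorphism $z\colon E\to\cO'$ gives the unitary Banach space representation
\[
\Pi_z=\Hom^{\mathrm{cts}}_{\cO'}(Q_1\otimes_{E,z}\cO',L').
\]

On the Galois side, let $R$ be the universal deformation ring with determinant $\psi$ of the non-split representation $\bar\rho_p=\begin{mat}\bar\delta_2&*\\0&\bar\delta_1\end{mat}$ of $\sG_{\bQ_p}$. It is also the pseudodeformation ring of $\bar\delta_1+\bar\delta_2$.

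An \emph{algebraic weight} is a representation $\sigma_{a,b}=\Sym^{b-a-1}\cO^2\otimes{\det}^a$ of $K=\GL_2(\bZ_p)$ with $a+b=w$ and $b-a\geq2$. We write $\hT$ for its integrally normalized Hecke operator supported on $K\diag(p^n,1)K$. Our main result is Theorem \ref{thm:main}:

\begin{thm}
There is a unique isomorphism of $\cO$-algebras $\Sh\colon R\to E$ with the following property. For every $z$ and every algebraic weight $\sigma_{a,b}$, the space $\Hom_K(\sigma_{a,b},\Pi_z)$ is non-zero if and only if the deformation $\rho$ classified by $z\circ\Sh$ is crystalline with Hodge--Tate weights $na$ and $nb$, and in this case $\hT$ acts on it by $p^{nb}\tr(\varphi\mid D_{\mathrm{cris}}(\rho))$.

Moreover, the block $\mathfrak{B}$ is $R$-linearly equivalent to the block of $\GL_2(\bQ_p)$ attached to $\bar\delta_1\oplus\bar\delta_2$.
\end{thm}

The formula for $\hT$ says that $\Sh$ interpolates Flicker's correspondence on unramified representations. Corollary \ref{cor:banach} spells out what this means for Banach space representations.

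\begin{thm}
For every finite extension $L'/L$, the isomorphism $\Sh$ induces a bijection $\rho\mapsto\wt\Pi(\rho)$ of isomorphism classes
\[
\left\{\begin{array}{c}
\text{Absolutely irreducible}\\
\rho\colon\sG_{\bQ_p}\to\GL_2(L')\text{ with}\\
\det\rho=\psi,\ \bar\rho^{\mathrm{ss}}=\bar\delta_1\oplus\bar\delta_2
\end{array}\right\}\cong
\left\{\begin{array}{c}
\text{Absolutely irreducible admissible}\\
\text{unitary $L'$-Banach representations}\\
\text{in $\mathfrak{B}$, other than principal series}
\end{array}\right\}.
\]
If $\rho$ is crystalline with Hodge--Tate weights $na,nb$ and $b-a\geq 2$, then $\wt\Pi(\rho)$ is the universal unitary completion of the corresponding locally algebraic representation.
\end{thm}

The local part of the proof shows that $E\cong\cO\br{x,y,c}$, where $c=0$ is the locus of principal series. The key point is commutativity. We deduce it from a bound for the rank of Colmez's functor on completions of locally algebraic representations (Proposition \ref{prop:BB}).

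For the global part we use a sequence of regular hypersurfaces $h_m=0$ in $\Spec R$, each of which is the deformation space of a Galois representation of a totally real field. We base change its classical points to a CM field and descend them to the covering group. Admissibility of completed cohomology bounds the dimension of the Zariski closure of the resulting points. Two numerical identities (Lemma \ref{lem:numerics}) then force this closure to contain the graph of an isomorphism onto a hypersurface of $\Spec E$. As $m$ grows, the hypersurfaces approach the special fiber, and this allows us to glue the isomorphisms.

\subsection{Outlook}
We do not treat the supersingular blocks, nor the principal series with $\bar\delta_1=\bar\delta_2$. For each central character these involve only finitely many irreducible representations (Remark \ref{rem:finite}). We also prove compatibility with Flicker's correspondence only for the algebraic weights above. This determines $\Sh$, but it would be interesting to have the compatibility for all locally algebraic types.

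\subsection{Conventions and notations}
We write $B=TN$ for the upper triangular subgroup of $G$, $Z$ for the center, $I\supset I_1$ for the Iwahori and pro-$p$ Iwahori subgroups, and $N_0=N\cap K$. Further, $T_0=T\cap K=H\times T_1$ with $T_1$ pro-$p$ and $H$ of order prime to $p$. The subgroups of $n$-th powers are $T^n$ and $Z^n$. We put
\[
s=\begin{mat}0&1\\1&0\end{mat},\quad u(\beta)=\begin{mat}1&\beta\\0&1\end{mat},\quad \hF=\begin{mat}p&0\\0&1\end{mat},\quad t=\hF^n,\quad U=\sum_{\beta\in\bZ_p/p^n}u(\beta)t .
\]
Uniformizers correspond to geometric Frobenius elements, $\varepsilon$ has Hodge--Tate weight $1$, $D_{\mathrm{cris}}$ is covariant, and $\val(p)=1$. We assume that $k$ contains $\bF_{p^2}$ and an $n$-th root of $\bar\delta_1\bar\delta_2(p)$. Pontryagin duality is denoted by $(-)^\vee$. A \emph{point} of a complete semilocal $\cO$-algebra is a continuous $\cO$-algebra map to $\ol\bZ_p$. Completed local rings at points are formed after inverting $p$ and extending scalars.

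\section{Genuine representation theory}

In this section we prove the finiteness statements needed to speak of blocks, and we determine the injective envelopes of $\pi_1$ and $\pi_2$. Unless stated otherwise, representations are smooth, $\cO$-torsion, and have central character $\iota\boxtimes\zeta$.

\subsection{Recollection}\label{sec:recollection}
We use the untwisted cover of \cite[\S0.1]{KP}. It splits compatibly over $K$ and over the mirabolic subgroup $P=\begin{mat}\bQ_p^\times&\bQ_p\\0&1\end{mat}$, and we regard both as subgroups of $\wt{G}$. The normal closure of $N$ contains $\mu_n$. Hence $N$ acts non-trivially on every non-zero representation of $\wt G$, and no such representation is finite.

The commutator of lifts of $\diag(t_1,t_2)$ and $\diag(t_1',t_2')$ is the product of Hilbert symbols $(t_1,t_2')(t_2,t_1')$. The center of $\wt{T}$ is $\mu_n\times T^n$, and this decomposition is stable under $s$. A genuine character of the center determines an irreducible representation of $\wt{T}$. It has dimension $n^2$ and is induced from $\mu_n\times T^nT_0$. Let $\Xi_i$ be the set of the $n^2$ characters of $H$ occurring in $\tau_i$. It is a coset of the group of characters $\theta$ with $\theta^n=1$.

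Put $\cK=\mu_n\times KZ^n$ and $\cInd=\cInd_{\cK}^{\wt{G}}$. We extend algebraic weights to $\cK$ using $\iota\boxtimes\zeta$. A \emph{Serre weight} is an irreducible representation of $\cK$. The element $s\hF$ takes an $I$-eigenvector with character $\chi$ to one with character $\chi^s\theta$, where $\theta^n=1$ and $\theta\neq\theta^s$. So every non-zero representation contains an $I$-eigenvector with $\chi\neq\chi^s$, and therefore a Serre weight of dimension greater than one.

For $\sigma=\Sym^r\otimes{\det}^a$ with $r\geq1$, over $\cO$ or by reduction over $k$, define
\[
\hT[1,v]=\sum_{g\in KtK/K}[g,\,p^{n(r+a)}g^{-1}v]\in\cInd\sigma .
\]
Here $KtK\subset\wt{G}$ maps injectively to $G$, because $t$ centralizes $T_0$. The cosets are represented by lifts of the primitive matrices $\begin{mat}p^j&\beta\\0&p^{n-j}\end{mat}$ with $\beta\in\bZ_p/p^j$. Let $e\in\sigma$ be the highest weight vector. Modulo $p$, only the terms with $j=n$ are non-zero on $e$. The terms with $j>0$ have image in $ke$ modulo $p$, and $e$ vanishes in $\sigma_{N_0}$. Hence
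\begin{equation}\label{eq:T}
\hT[1,e]\equiv U[1,e],\qquad \hT\equiv \diag(1,p^n)\circ\mathrm{pr}\ \text{ on }(\cInd\sigma)_N \pmod p,
\end{equation}
where $\mathrm{pr}$ is the projection of $\sigma_{N_0}$ onto the lowest weight line.

In characteristic zero, the genuine Iwahori--Hecke algebra of $\wt{G}$ is isomorphic to that of $G$, with $t$ in the role of $\hF$; see \cite{FK,Sav}. For $\sigma=\sigma_{a,b}$ we thus have
\[
(\cInd\sigma)\otimes\ol\bQ_p/(\hT-\lambda)=\sigma\otimes\pi_\lambda,
\]
where $\pi_\lambda$ is smooth and has the constituents of an unramified principal series. The operator $p^{n(b-1)}U$ acts on the two-dimensional space $\pi_\lambda^I$ with characteristic polynomial
\begin{equation}\label{eq:hecke}
Y^2-\lambda Y+p^{n(b-a)}\psi(p).
\end{equation}
The Jacquet module of $\pi_\lambda$ has dimension $2n^2$, and its space of Whittaker functionals has dimension $n^2$. The representation $\pi_\lambda$ is irreducible unless the roots of \eqref{eq:hecke} have ratio $p^{\pm1}$. In that case its only non-zero proper quotient is the exceptional representation, for which the two dimensions are $n^2$ and $n(n-1)/2$ \cite[Theorems I.2.9 and I.3.5]{KP}.

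\subsection{Finiteness results}
As in \cite{Wit2}, we study representations of $\wt{G}$ through their restriction to $P$. Let $P^+=\begin{mat}\bZ_p\setminus\{0\}&\bZ_p\\0&1\end{mat}$ and $X=u(1)-1$. Of Colmez's functor we only need the rank.

\begin{definition}
Let $V$ be a representation of $\wt{G}$ over $k$. A $P^+$-stable subspace $V'$ is \emph{absorbing} if $V=\bigcup_j\hF^{-j}V'$. We let $\rk V$ be the least $k\br{X}$-rank of the dual of an absorbing subspace.
\end{definition}

\begin{lem}\label{lem:rank}
If $V_1\subset V$ is a subrepresentation, then $\rk V\geq\rk V_1+\rk V/V_1$. If $V\neq0$, then $\rk V\geq1$. Finally, $\rk\pi_i\geq n^2$.
\end{lem}

\begin{proof}
An absorbing subspace of $V$ induces absorbing subspaces of $V_1$ and $V/V_1$. If $V'^\vee$ is torsion, then it is killed by a power of $X$ by Baire's theorem. Some $p^mN_0$ then acts trivially on $V'$, so $N$ acts trivially on $V$ and $V=0$. Lastly, the functions in $\pi_i$ supported on the big cell form the space $C_c^\infty(N,\tau_i^s)$, and every absorbing subspace contains $C^\infty(N_0,\tau_i^s)$.
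\end{proof}

The next proof adapts an argument of Emerton \cite{Eme08}. For $n=2$, compare \cite[Theorem 5.17]{Wit1}.

\begin{prop}\label{prop:finite}
Let $\sigma$ be a Serre weight and $V=\cInd\sigma$. Every proper quotient of $V$ is admissible of finite length, and $V$ has no irreducible subrepresentation.
\end{prop}

\begin{proof}
By the Iwasawa decomposition, $V_N$ is compactly induced from the line $\sigma_{N_0}$. Its $H$-eigenspaces are permuted transitively by $\wt{T}$, and each is free of rank one over $k[t^{\pm1}]$. So every non-zero $\wt{T}$-stable subspace of $V_N$ has infinite dimension and finite codimension.

We claim that a non-zero subrepresentation of $V$ has non-zero image in $V_N$. View $0\neq f\in V$ as a function on the vertices $\wt{G}/\wt{Z}K$ of the tree, and let $o$ be a vertex of its support at maximal distance from the origin. The fiber at $o$ is a sum of twists of $\sigma$, and $\dim\sigma\leq p$. Hence $f(o)$ has non-zero image in the coinvariants of the unipotent group attached to at least one of $p$ outward directions. Choose an end in that direction. The horocycle through $o$ centered at this end meets the support of $f$ only in $o$. So a translate of $f$ is non-zero in $V_N$, as claimed.

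Let $\ol{V}$ be a proper quotient, so that $\ol{V}_N$ is finite. Let $W\subset \ol V$ be the $\wt{Z}$-span of the image of $\sigma$, and put $W_m=\sum_{l\leq m}k\br{X}\hF^lW$ and $V^+=\bigcup_mW_m$. The subspace $V^+$ is absorbing. The finitely generated $k[\hF]$-module $V^+/XV^+$ has localization $\ol{V}_N$, so it is finite. Thus $\hF^iW\subset W_{i-1}+XW_j$ for some $i\leq j$. Applying powers of $\hF$ gives
\[
\dim W_m[X]=\dim W_m/XW_m\leq j\dim W\quad\text{for all }m .
\]
So $V^+[X]$ is finite and $\rk\ol{V}<\infty$. By Lemma \ref{lem:rank}, $\ol{V}$ has finite length. The space $V^+$ is spanned by the fibers over an $I$-stable half of the tree, so it is an admissible representation of $I$. Hence $\ol{V}=V^++sV^+$ is admissible.

Finally, $V$ is reducible, since it has a non-zero map to a principal series, and the latter has no subrepresentation with infinite Jacquet module (Lemma \ref{lem:PS}(i) below, whose proof is independent of this proposition). So every irreducible representation is a proper quotient of some $\cInd\sigma'$ and has finite Jacquet module. By the claim it cannot embed in $V$.
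\end{proof}

By induction on the length of a generating $\cK$-module, finitely generated representations are noetherian, and they are admissible if and only if they have finite length. For $G$, the following consequence is found in \cite[\S5]{Pas13} and \cite{DEG1}.

\begin{cor}\label{cor:inj}
The injective envelope $J$ of a locally admissible representation is locally admissible.
\end{cor}

\begin{proof}
Let $J'$ be the locally admissible part of $J$. Suppose that $J/J'$ contains a Serre weight $\sigma$, which we may take of dimension greater than one. Let $Y\subset J$ be generated by a finite $\cK$-module mapping onto $\sigma$. Then $Y'=Y\cap J'$ is finitely generated, hence admissible. As $Y$ is not admissible, $Y/Y'=\cInd\sigma$. The group $\Ext^1(\cInd\sigma,Y')=\Ext^1_{\cK}(\sigma,Y')$ is finite, so it is killed by some $0\neq f\in k[\hT]$. The endomorphism $f$ is non-zero by \eqref{eq:T}, hence injective by Proposition \ref{prop:finite}. It lifts to a map $\cInd\sigma\to Y$ whose image meets $J'$ trivially. This is a contradiction.
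\end{proof}

\subsection{The block $\mathfrak{B}$}
Write $\Ind=\Ind_{\wt{B}}^{\wt{G}}$ and $\alpha(\diag(t_1,t_2))=\varepsilon(t_1/t_2)$. For a representation $V$ of $\wt{B}$ put
\[
H_i(V)=\varinjlim_mH_i(p^{-m}N_0,V).
\]
These are representations of $\wt T$. We have $H_0(V)=V_N$, $H_1(V)=V^{N_0}[U^{-1}]\otimes\alpha$, and $H_i(V)=0$ for $i\geq2$. If $V$ is a locally admissible representation of $\wt G$, then $V^{N_0}[U^{-1}]$ is the summand $V^{\ord}$ of $V^{N_0}$ on which $U$ is invertible. The Bruhat filtration gives
\begin{equation}\label{eq:H}
H_0(\Ind\tau)=\tau,\qquad H_1(\Ind\tau)=\tau^s\otimes\alpha .
\end{equation}
In particular $H_1(\pi_2)=\tau_1$. Everything in this subsection is symmetric in the indices $1$ and $2$. For part (iii) of the next lemma in the linear case, compare \cite{Hey}.

\begin{lem}\label{lem:PS}
\begin{enumerate}
\item[{\rm(i)}] If $\tau$ is absolutely irreducible, then so is $\Ind\tau$.
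\item[{\rm(ii)}] If $V$ is locally admissible, then $\Hom_{\wt{G}}(\pi_2,V)=\Hom_{\wt{T}}(\tau_1,H_1(V))$.
\item[{\rm(iii)}] If $\cJ$ is an injective representation of $\wt{T}$, then $\Ext^i_{\wt{G}}(V,\Ind\cJ)=\Hom_{\wt{T}}(H_i(V),\cJ)$ for all $V$ and $i$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) A non-zero $\wt{B}$-stable subspace of $C_c^\infty(N,\tau^s)$ contains a non-zero constant function on some $p^{-m}N_0$, so it is everything. Thus $\Ind\tau$ has two $\wt{B}$-constituents, one of which is finite. But $\wt{G}$ has no non-zero finite representations.

(ii) The right-hand side is the space of $v\in V^{N_0}[p]$ on which $T_0$ acts by a fixed character $\chi$ and $U$ acts by $\lambda=\bar\delta_1(p)$. Since $U$ lowers the level, such a $v$ is fixed by $I_1$. It therefore suffices to show that
\[
Y=\bigl(\cInd_{\mu_nZ^nI}^{\wt{G}}\chi\bigr)/(U-\lambda),
\]
which maps onto $\pi_2$, is irreducible. If $v$ is its generator, then $v$ and $sv$ generate $Y$ over $\wt{B}$. The $\wt{B}$-span $Y_0$ of $v$ is a quotient of $C_c^\infty(N,\tau_2^s)$. We have $su(\beta)t\in\wt{B}I$ for $\beta\notin p^n\bZ_p$, so $\lambda sv\equiv\diag(1,p^n)sv$ modulo $Y_0$. By smoothness $N$ fixes $sv$ in $Y/Y_0$, so $Y/Y_0$ is finite. We conclude as in (i).

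(iii) The left-hand side is $\Ext^i_{\wt{B}}(V,\cJ)$. Both sides are $\delta$-functors on representations of $\wt{B}$, and they agree for $i=0$. So it is enough to find an epimorphism onto $V$ which is zero on $H_1$. Now $V$ is a quotient of a sum of representations compactly induced from $\cO/p^m$, where the inducing groups are $\mu_nZ^nN'T'$ with $N'\subset N$ and $T'\subset T$ small. Replacing $N'$ by $p^mN'$ gives such an epimorphism.
\end{proof}

Let $\cO\br{x,y}$ be the deformation ring of $\bar\delta_1$. We denote the universal character by $\delta_1$, with $\delta_1(p)=[\bar\delta_1(p)]+x$ and $\delta_1(1+p)=1+y$, and we put $\delta_2=\psi\delta_1^{-1}$. Let $\cJ_i$ be an injective envelope of $\tau_i$. Then $\End(\cJ_1)=\cO\br{x,y}$, the module $\cJ_1^\vee$ is free of rank $n^2$ over this ring, and $\diag(t_1^n,t_2^n)$ acts on $\cJ_1$ by $\delta_1(t_1)(\delta_2\varepsilon^{-n})(t_2)$. We let $\cO\br{x,y}$ act on $\cJ_2$ in the same way, with $\delta_1$ and $\delta_2$ interchanged.

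Put $\bI_i=\Ind\cJ_i$. Let $J_i$ be an injective envelope of $\pi_i$, and let $Q_i=J_i^\vee$. The following is the analogue of \cite[Corollary 7.7]{Pas13}.

\begin{prop}\label{prop:block}
There are exact sequences
\[
0\to\bI_1\to J_1\to J_2\to0,\qquad 0\to\bI_2\to J_2\to J_1\to0,
\]
and $J_i^{\ord}=\bI_i^{\ord}$. The set $\mathfrak{B}$ is a block.
\end{prop}

\begin{proof}
By Frobenius reciprocity $\bI_1$ has socle $\pi_1$, so it embeds in $J_1$. The quotient is locally admissible by Corollary \ref{cor:inj}, and injective by Lemma \ref{lem:PS}(iii) with $i=2$. For irreducible $\pi$ we have
\[
\Hom(\pi,J_1/\bI_1)=\Ext^1(\pi,\bI_1)=\Hom(H_1(\pi),\cJ_1).
\]
By Lemma \ref{lem:PS}(ii), this is a line if $\pi\cong\pi_2$ and zero otherwise. Hence $J_1/\bI_1\cong J_2$. The proof of Lemma \ref{lem:PS}(ii) applies to any principal series and shows that $H_1(J_1)$ has irreducible socle. It contains the injective object $H_1(\bI_1)$, so the two are equal.

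Let $\pi\notin\mathfrak{B}$ be irreducible. The exact sequences give $\Ext^1(\pi,\pi_i)=0$. Let $V$ be an extension of $\pi_2$ by $\pi$. Since $\tau_1$ occurs neither in $H_0(\pi)$ nor in $H_1(\pi)$, it embeds in $H_1(V)$. So the extension splits by Lemma \ref{lem:PS}(ii). The same holds for $\pi_1$.
\end{proof}

From now on $E=\End(J_1)$; we will see that this is the center of $\mathfrak B$. Let $c\in E$ be the composite $J_1\to J_2\to J_1$. It is surjective, and it is locally nilpotent because it kills the socle. Applying $\Hom(-,J_1)$ to the two sequences gives
\begin{equation}\label{eq:Emodc}
E/Ec=\End(\bI_1)=\cO\br{x,y}.
\end{equation}
We fix lifts $x,y\in E$. The ring $E$ also acts on $J_2=J_1/\bI_1$. The connecting map $H_1(J_2)\to H_0(\bI_1)$ is injective by Proposition \ref{prop:block}, hence bijective. By \eqref{eq:H}, it follows that $E$ acts on $\bI_2$ through the action of $\cO\br{x,y}$ defined above.

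\section{Locally algebraic vectors and the center}

We now determine the ring $E$, and we collect the properties of its locally algebraic points which enter the global argument.

\subsection{The modules $M(\sigma)$}
For a continuous representation $W$ of $\cK$ on a finitely generated $\cO$-module, put
\[
M_i(W)=\Hom_{\cK}(W,J_i)^\vee,\qquad \ol{M}_i(W)=\Hom_{\cK}(W,\bI_i)^\vee=(W_{N_0})_{\Xi_i}\br{x}.
\]
The subscript $\Xi_i$ denotes the sum of the $H$-eigenspaces with character in $\Xi_i$. The functors $M_i$ are exact, since $J_i$ is injective as a representation of the open subgroup $\cK$. We write $M=M_1$.

\begin{lem}\label{lem:serre}
For a Serre weight $\sigma$ we have $M(\sigma)=\ol{M}_1(\sigma)$. This is $E/(p,y,c)=k\br{x}$ if $\sigma_{N_0}\in\Xi_1$, and zero otherwise.
\end{lem}

\begin{proof}
Suppose that $\dim\sigma>1$. By \eqref{eq:T}, $\hT$ is invertible on $\Hom_{\cK}(\sigma,\bI_i)$. As $J_1$ is filtered by copies of the $\bI_i$, the locally finite operator $\hT$ is invertible on $\Hom_{\cK}(\sigma,J_1)$. By \eqref{eq:T} again, every map $\sigma\to J_1$ sends $e$ into $J_1^{\ord}\subset\bI_1$.

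If $\dim\sigma=1$, let $\chi=\sigma|_I$, so that $\Ind_I^K\chi=\sigma\oplus\sigma'$ with $\dim\sigma'=p$. The element $s\hF$ identifies $M(\Ind_I^K\chi)$ with $M(\Ind_I^K\chi\theta)$. By the first case, the latter is free over $k\br{x}$, of rank two if $\chi\in\Xi_1$ and of rank zero otherwise. So the surjection onto $\ol{M}_1(\sigma)\oplus\ol{M}_1(\sigma')$ is bijective.
\end{proof}

Consequently, if $W$ is $\cO$-free, then $M(W)$ is finite free over $\cO\br{x}$, and $y$ and $c$ act nilpotently on $M(W)/p$. Also $Q_1$ is finitely generated and projective among compact $\cO\br{x}\br{K}$-modules with its central character.

For an algebraic weight $\sigma$ we decompose $M_i(\sigma)=M_i(\sigma)^{\ord}\oplus M_i(\sigma)^{\no}$, where $\hT$ is invertible on the first summand and topologically nilpotent on the second. We call $\sigma_{a,b}$ \emph{ordinary} if $\bar\delta_1=\omega^{na}$ on $\bZ_p^\times$.

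\begin{lem}\label{lem:numerics}
Let $\sigma=\sigma_{a,b}$.
\begin{enumerate}
\item[{\rm(i)}] If $\sigma$ is not ordinary, then $M(\sigma)^{\ord}=0$. Otherwise $M(\sigma)^{\ord}\cong\cO\br{x}$, with $c=0$, $1+y=(1+p)^{na}$ and $\hT=\delta_2(p)+p^{n(b-a)}\delta_1(p)$.
\item[{\rm(ii)}] The rank of $M(\sigma)$ over $\cO\br{x}$ is $2n(b-a)/(p^2-1)+O(1)$.
\item[{\rm(iii)}] The cokernel of $M_{3-i}(\sigma)^{\no}\to M_i(\sigma)^{\no}$ is $C_i\br{x}$, for an $\cO$-module $C_i$ of length
\[
\nu_i(\sigma)=\sum\val(b-j).
\]
The sum is over the integers $j$ with $a<j<b$ and $\omega^{nj}=\bar\delta_i$ on $\bZ_p^\times$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $r=b-a-1$ and let $e_0=e,e_1,\dots,e_r$ be the monomial basis of $\sigma$. The augmentation ideal of $\cO\br{N_0}$ is generated by the $H$-eigenvector $\xi=\sum_{\beta\in\mu_{p-1}}\beta^{-1}u(\beta)$. We have $\xi e_l=(p-1)le_{l-1}$ plus terms of smaller index. So $\sigma_{N_0}$ is the sum of $\cO e_r$ and a torsion module. The element $\diag(\beta,1)$ acts on $e_{l-1}$ by $\beta^{b-l}$, so the $\Xi_i$-part $C_i$ of the torsion has length $\nu_i(\sigma)$. By \eqref{eq:T}, $\ol{M}_i(\sigma)^{\no}=C_i\br{x}$ and $\ol{M}_i(\sigma)^{\ord}\cong(\cO e_r)_{\Xi_i}\br{x}$. This proves (iii).

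As in Lemma \ref{lem:serre}, a map $\sigma/p\to J_1$ in the ordinary summand sends $e$ into $\bI_1$. Modulo $p$ the image of $\hT$ lies in the $\wt{G}$-span of $[1,e]$, so the whole map lands in $\bI_1$. Hence $M(\sigma)^{\ord}\to\ol{M}_1(\sigma)^{\ord}$ is bijective modulo $p$, and therefore bijective. The value of $\hT$ is its Satake transform. This proves (i).

For (ii), recall that $\Sym^rk^2$ is an extension of a representation $\Ind_I^K\chi$ by $\Sym^{r-p-1}k^2\otimes\det$ when $r>p$. In $p-1$ successive steps, $\chi$ runs through all characters with the given central character. The rank of $M(\Ind_I^K\chi)$ is the number of members of the pair $(\chi,\chi^s)$ lying in $\Xi_1$. So these $p-1$ steps contribute $2n$.
\end{proof}

\subsection{Unitary completions}
Let $\sigma=\sigma_{a,b}$, and let $\lambda$ lie in the maximal ideal $(\varpi)$ of the ring of integers $\cO'$ of a finite extension $L'$. Put
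\[
\Theta=(\cInd\sigma)\otimes\cO'/(\hT-\lambda),
\]
and let $\Theta_{\tf}$ be its torsion-free quotient. The $\varpi$-adic completion $\Pi^\circ$ of $\Theta_{\tf}$ is a unit ball in the universal unitary completion $\Pi$ of $\sigma\otimes\pi_\lambda$. We describe the dual of $\Pi$ by distributions, following the idea of \cite{BB}.

\begin{prop}\label{prop:BB}
We have $\rk(\Theta_{\tf}/\varpi)\leq2n^2$, and the torsion submodule of $\Theta$ is killed by a power of $p$.
\end{prop}

\begin{proof}
For the first assertion we may assume $\Pi\neq0$, and we may enlarge $L'$. Let $\sigma\otimes\pi$ be the image of $\sigma\otimes\pi_\lambda$ in $\Pi$. Let $D\subset\pi^{I_1}$ be the part on which $U_1=\sum_{\beta\in\bZ_p/p}u(\beta)\hF$ is invertible. It maps isomorphically onto $\pi_N$, it is stable under $\wt Z$, and it contains the spherical vector.

Put $r=b-a-1$. Identify $\sigma\otimes L'$ with the polynomials of degree at most $r$ in a variable $z$, on which $N$ acts by translation. Define a map $j$ on $D$-valued functions on $\bZ_p$ which are locally polynomial of degree at most $r$ by
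\[
j(f\,1_{\beta+p^m\bZ_p}\otimes v)=f\otimes u(\beta)\hF^mU_1^{-m}v .
\]
Its image $\pi^+$ is $P^+$-stable, and $\bigcup_m\hF^{-m}\pi^+=\sigma\otimes\pi$ because $\wt{G}=P\wt{Z}K$. So $(\pi^+\cap\Pi^\circ)/\varpi$ is absorbing in $\Theta_{\tf}/\varpi$. It therefore suffices to show that the $\cO'\br{X}$-module $\mathcal{N}$ of bounded functionals on $\pi^+$ has rank at most $\dim D$.

Let $v$ be a generalized eigenvector of $p^{b-1}U_1$ of slope $\gamma$. Then $n\gamma$ is the valuation of a root of \eqref{eq:hecke}, so $\gamma<r+1$. We have
\[
j\Bigl(\bigl(\tfrac{z-\beta}{p^m}\bigr)^l1_{\beta+p^m\bZ_p}\otimes v\Bigr)=u(\beta)\hF^m\bigl(z^l\otimes(p^{b-1}U_1)^{-m}v\bigr),
\]
and this has norm $O(p^{m\gamma})$. By the theorem of Amice--V\'elu and Vishik \cite[\S II.3]{Col1}, for $\ell\in\mathcal{N}$ the functional $\ell\circ j(-\otimes v)$ extends uniquely to a distribution of order $\gamma$. Taking Amice transforms, we embed $\mathcal{N}$ in $\mathcal{R}^+\otimes D^*$, where $\mathcal{R}^+$ is the ring of analytic functions on the open unit disc. The determinant $\Delta$ of any $\dim D$ elements of $\mathcal{N}$ is $O(\log^\Sigma)$, where $\Sigma$ is the sum of the slopes on $D$.

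Let $\eta\neq1$ be a root of unity of order $p^m$. The vectors $j(\eta^z\otimes v)$, viewed in $\pi$, transform under $N_0$ by a character of conductor $p^m$. They are fixed by $\diag(1+p^m\bZ_p,1)$, which permutes the extensions of this character to $N$ transitively. So they are determined by their images in a single twisted Jacquet module. They thus span a space of dimension at most $\mathrm{wh}$, the dimension of the space of Whittaker functionals of $\pi$. For $v$ in a subspace of dimension $\dim D-\mathrm{wh}$, we get $j(z^l\eta^z\otimes v)=0$ for all $l\leq r$. Hence $\Delta$ vanishes at $\eta-1$ to order at least
\[
\Sigma'=(b-a)(\dim D-\mathrm{wh}).
\]
If $\pi=\pi_\lambda$, then $\Sigma=n^2(b-a)=\Sigma'$. If $\pi$ is exceptional, then
\[
\Sigma\leq\tfrac12\bigl(n^2(b-a)+n\bigr)\leq\tfrac12(b-a)(n^2+n)=\Sigma'.
\]
In both cases $\Delta$ is the product of $(\log(1+X)/X)^{\Sigma'}$ and an element of $\cO'\br{X}[1/p]$.

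The span of $\mathcal{N}$ over the fraction field of $\mathcal{R}^+$ is stable under $\diag(1+p\bZ_p,1)$. This group acts trivially on $D$, and its invariants in the fraction field are $L'$. So the span is defined over $L'$. If it were proper, some $v\neq0$ would satisfy $\ell(1\otimes v)=0$ for all $\ell$, contradicting the Hahn--Banach theorem. So some $\Delta$ is non-zero. Cramer's rule now shows that $\mathcal{N}$ has rank $\dim D\leq2n^2$.

For the second assertion, let $\operatorname{gl}$ denote length in the quotient category by the locally admissible representations. By Proposition \ref{prop:finite}, the representation $Y_m=(\cInd\sigma)\otimes\cO'/\varpi^m$ is noetherian, has $\operatorname{gl}(Y_m)<\infty$, and has no non-zero subobject with $\operatorname{gl}=0$. In characteristic zero $\hT$ enlarges supports, so $\hT-\lambda$ is injective. Its kernel and cokernel on $Y_m$ are therefore $\Theta[\varpi^m]$ and $\Theta/\varpi^m$, and these have the same $\operatorname{gl}$. Hence
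\[
\operatorname{gl}\bigl(\Theta[\varpi^{m+1}]/\Theta[\varpi^m]\bigr)=\operatorname{gl}\bigl(\varpi^m\Theta/\varpi^{m+1}\Theta\bigr).
\]
For large $m$, the object on the right is $\Theta_{\tf}/\varpi$ by noetherianity, and this has finite length. The object on the left embeds in $Y_1$, so it vanishes.
\end{proof}

It follows that there is a power of $p$ with the following property. For every injective representation $J$ over $\cO'$, it kills the cokernel of $\hT-\lambda$ on $\Hom_{\cK}(\sigma,J)$, as well as the quotient of the kernel by $\Hom_{\wt{G}}(\Theta_{\tf},J)$.

\subsection{The center}
Let $E_\sigma$ be the algebra generated by $E$ and $\hT$ on $M(\sigma)$. Let $Q^0\subset Q_1$ be the summand on which $Z\cap K$ acts by $z^{1-w}$. Then $Q_1=\bigoplus_{j=0}^{n-1}\hF^jQ^0$, and $Q^0$ is projective over the corresponding quotient $\Omega$ of $\cO\br{K}$.

We use the capture argument of \cite[\S2.4]{CDP}. Polynomial functions are dense, so an element of $\Omega$ which kills all algebraic representations with this central character is zero. We may omit the one-dimensional one, since $\Omega$ has no non-zero ideal of finite $\cO$-rank. For a finite set $\Sigma$ of algebraic weights, let $\Omega_\Sigma$ be the image of $\Omega$ in $\prod_{\sigma\in\Sigma}\End(\sigma^*)$, and put $Q_\Sigma=\Omega_\Sigma\otimes_\Omega Q^0$. Then $Q_\Sigma$ is of the form $M(W)$ with $W$ free over $\cO$, and
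\begin{equation}\label{eq:capture}
Q^0=\varprojlim_\Sigma Q_\Sigma,\qquad Q_\Sigma[1/p]=\bigoplus_{\sigma\in\Sigma}\sigma^*\otimes M(\sigma)[1/p].
\end{equation}

\begin{prop}\label{prop:center}
\begin{enumerate}
\item[{\rm(i)}] We have $E=\cO\br{x,y,c}$ and $\End(J_1\oplus J_2)\cong\begin{mat}E&E\\cE&E\end{mat}$. In particular, $E$ is the center of $\mathfrak{B}$. The $E$-module $Q_1$ is topologically free.
\item[{\rm(ii)}] The module $M(\sigma)[1/p]$ is invertible over $E_\sigma[1/p]$. A point of $E_\sigma$ is determined by the value $\lambda$ of $\hT$, and the completed local ring there is a power series ring in $\hT-\lambda$.
\item[{\rm(iii)}] If such a $\lambda$ is not a unit, then $(\Theta_{\tf}/\varpi)^{\mathrm{ss}}=\pi_1\oplus\pi_2$.
\end{enumerate}
\end{prop}

\begin{proof}
We claim that $M(\sigma)\otimes L'/(\hT-\lambda)$ has dimension at most one for all $\lambda\in\cO'$. For units this follows from Lemma \ref{lem:numerics}(i). Otherwise, the dimension of $M_i(\sigma)\otimes L'/(\hT-\lambda)$ is the multiplicity of $\pi_i$ in $\Theta_{\tf}/\varpi$. By Lemma \ref{lem:numerics}(iii) these two spaces surject onto each other, so the multiplicities agree. Lemma \ref{lem:rank} and Proposition \ref{prop:BB} now give the claim and (iii).

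Thus $M(\sigma)\otimes L'/(\hT-\lambda)^j$ is cyclic over $L'[\hT]$, and $E$ acts on it through polynomials in $\hT$. By Krull's theorem, $M(\sigma)$ embeds in the product of these modules. By \eqref{eq:capture}, $E$ acts faithfully on $\prod_\sigma M(\sigma)$. So $E$ is commutative. Since $M(\sigma)$ is free over $\cO\br{x}$, we also obtain (ii).

The element $c$ is injective on $Q_1$, and $Q_1/c$ is an extension of the topologically free $\cO\br{x,y}$-modules $\bI_i^\vee$. Together with \eqref{eq:Emodc}, this gives the structure of $E$ and the freeness. The map $E\to\End(J_2)$ is bijective modulo $c$, hence bijective. By Proposition \ref{prop:block}, $\Hom(J_1,J_2)$ and $\Hom(J_2,J_1)$ are freely generated by the two given maps.
\end{proof}

We let $\sE_\sigma\subset\ol\bZ_p$ be the set of values of $\hT$ at points of $E_\sigma$, and $\sE_\sigma^{\no}$ its subset of non-units. The point of $E$ determined by $\lambda\in\sE_\sigma$ is denoted by $z_{\sigma,\lambda}$.

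\subsection{The linear group}\label{sec:linear}
Our definitions also make sense for $G$ itself, with the same $\bar\delta_i$ and $\psi$ and with $n$ replaced by $1$. We have $\bar\delta_1/\bar\delta_2\neq1,\omega^{\pm1}$, since $\omega$ is non-trivial on $\mu_n$. In this case the following is known; see \cite[Corollaries 7.7 and 8.7, Appendix B]{Pas13}, \cite[\S6]{Pas15} and \cite[\S2]{CEGGPS}.

\begin{thm}\label{thm:linear}
For $G$, the statements of Proposition \ref{prop:block}, Lemma \ref{lem:serre} and Proposition \ref{prop:center}{\rm(i), (ii)} hold with $R$ in place of $E$. The ideal $(c)\subset R$ is the ideal of reducibility, and the trace modulo $c$ is $\delta_1+\delta_2$. The points of the algebra attached to $\sigma_{a',b'}$ are the crystalline deformations of $\bar\rho_p$ with Hodge--Tate weights $a',b'$, and $\hT$ takes the value $p^{b'}\tr\varphi$ there.
\end{thm}

Lemma \ref{lem:numerics} follows for $G$ by the same proof. We identify $R/(c)=\cO\br{x,y}=E/(c)$. For $\sigma=\sigma_{a,b}$, we write $R_\sigma$, $\sR_\sigma$ and $\rho_{\sigma,\lambda}$ for the analogues of $E_\sigma$, $\sE_\sigma$ and $z_{\sigma,\lambda}$ attached to the weight $\sigma_{na,nb}$ of $G$.

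\begin{remark}\label{rem:match}
The quantities in Lemma \ref{lem:numerics} are the same for $(\wt{G},\sigma_{a,b})$ and for $(G,\sigma_{na,nb})$. This is clear for (i) and for the main term in (ii). For (iii), note that $\omega^{j'}=\bar\delta_i$ on $\bZ_p^\times$ forces $j'=nj$, and that $\val(nb-nj)=\val(b-j)$.
\end{remark}

\subsection{Density, duality and families}
Put $\Lambda=\cO\br{y,c}\subset E$.

\begin{lem}\label{lem:fu}
Let $Y\subset\Spec E$ be closed, finite over $\Lambda$, and of dimension at most two. The number of $\lambda\in\sE_\sigma$ with $z_{\sigma,\lambda}\in Y$ is bounded independently of $\sigma$.
\end{lem}

\begin{proof}
There are a distinguished polynomial $f\in\Lambda[x]$ and an element $0\neq g\in\Lambda$ which vanish on $Y$. Let $C$ be the first congruence subgroup of $\SL_2(\bZ_p)$. Then $Q_1/f$ is finitely generated over $\bZ_p\br{C}$, and $g$ is injective on it by Proposition \ref{prop:center}(i). So $Q_1/(f,g)$ has rank zero over $\bZ_p\br{C}$. By Fu's theorem \cite{Fu}, for a finitely generated $\bZ_p\br{C}$-module $Q$ of rank zero, $\dim H_0(C,Q\otimes\Sym^r\bQ_p^2)$ is bounded in $r$. This bounds the dimension of $M(\sigma)[1/p]/(f,g)$.
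\end{proof}

We denote by $E'$, $Q_1'$, $M'$ and so on the objects obtained by replacing $\iota$ with $\iota^{-1}$.

\begin{lem}\label{lem:dual}
There is a local homomorphism $\kappa\colon E'\to E$ with $\kappa(y'),\kappa(c')\in(p,y,c)$, which induces isomorphisms $E'_\sigma\cong E_\sigma$ preserving $\hT$ for all $\sigma$.
\end{lem}

\begin{proof}
Put $A=\cO\br{x'}$ and
\[
J^*=\varinjlim_C\,(Q_1')_C\otimes_AA^\vee,
\]
where $C$ runs through the open pro-$p$ subgroups of $\SL_2(\bQ_p)$ and the transition maps are transfers. The group $\wt{G}$ acts on $J^*$ with central character $\iota\boxtimes\zeta^{-1}$, commuting with $E'$. Since $Q_1'$ is finite free over $A\br{C}$ for small $C$, the representation $J^*$ is locally admissible and injective over $\cK$. Moreover, norm maps give
\[
\Hom_K(\sigma^*,J^*)=M'(\sigma)\otimes_AA^\vee
\]
for algebraic weights, and likewise with $A/p$ for Serre weights. Under these identifications, the operator of $Kt^{-1}K$ on the left is induced by that of $KtK$ on the right.

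Extend $\zeta$ to a character $\eta$ of $\bQ_p^\times$ equal to $z^{w-1}$ on $\bZ_p^\times$, and put $J=J^*\otimes\eta\circ\det$. We have $Kt^{-1}K=p^{-n}KtK$. Further, $\sigma^*\otimes\eta\circ\det\cong\sigma$ for algebraic weights. For Serre weights this holds up to twist by a character of order dividing $n$, which affects neither membership in $\Xi_1$ nor the action of $\hT$. We obtain $\hT$-equivariant isomorphisms
\begin{equation}\label{eq:dual}
\Hom_{\cK}(\sigma,J)^\vee\cong\Hom_A(M'(\sigma),A)
\end{equation}
for algebraic weights. For Serre weights of dimension greater than one, we obtain $\Hom_{\cK}(\sigma,J)\cong\Hom_{\cK}(\sigma,J_1)$ as $k[\hT]$-modules. When non-zero, these are isomorphic to $k\br{\hT-\bar\delta_2(p)}^\vee$.

By \eqref{eq:T} and Lemma \ref{lem:PS}(ii), the socle of $J$ is therefore $\pi_1$. The resulting embedding $J\to J_1$ is bijective on $\Hom_{\cK}(\sigma,-)$ for all these Serre weights. It splits over $\cK$, so its cokernel contains no such weight and vanishes. The action of $E'$ on $J=J_1$ defines $\kappa$. Its properties follow from \eqref{eq:dual} and Lemma \ref{lem:serre}.
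\end{proof}

The last lemma is a local form of the existence of a Coleman family through a critical refinement, as used in the infinite fern of \cite{GM}. It holds for $G$ as well, with the same proof.

\begin{lem}\label{lem:family}
Let $\sigma=\sigma_{a,b}$ be ordinary, and let $o\colon E\to\cO\br{x}$ give the action on $M(\sigma)^{\ord}$. Let $j\geq1$. Suppose that $\sigma'=\sigma_{a',b'}$, with $b'$ large enough and $b'\equiv b$ modulo $(p-1)p^i$ for $i$ large enough. Then there is a homomorphism $o'\colon E_{\sigma'}\to\cO\br{x}$ of $\cO\br{x}$-algebras with
\[
o'|_E\equiv o\quad\text{and}\quad o'(\hT)\equiv p^{n(b-a)}\delta_1(p)\pmod{p^j}.
\]
\end{lem}

\begin{proof}
Put $r=b-a-1$ and $\mu=p^{n(r+1)}\delta_1(p)$. Let $\mathcal{A}_\sigma=\cO\langle z/p\rangle$, with $(tf)(z)=f(p^nz)$ and
\[
(gf)(z)=\det(g)^{1-b}(g_{12}z+g_{22})^rf\Bigl(\frac{g_{11}z+g_{21}}{g_{12}z+g_{22}}\Bigr)\quad\text{for }g\in I .
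\]
The polynomials of degree at most $r$ form a lattice in $\sigma^*[1/p]$. Let $\cS_\sigma$ be the module of continuous $\cO\br{x}[I]$-linear maps $Q_1\to\mathcal{A}_\sigma\br{x}$. It carries commuting actions of $E$ and of $U=[ItI]$. The polynomials give a submodule $\cS^{\mathrm{cl}}_\sigma$, which is finite free over $\cO\br{x}$. The construction is exact in the coefficients, because $Q_1$ is projective.

We claim that $U-\mu$ is invertible on $(\cS_\sigma/\cS_\sigma^{\mathrm{cl}})[1/p]$. Modulo polynomials of degree at most $r$, the operator $p^{-n(r+1)}t$ is integral, and it reduces to the projection onto $(z/p)^{r+1}$. The torus $H$ acts on this line by $\diag(t_1,t_2)\mapsto t_1^{1-a}t_2^{-b}$. So modulo $(p,x)$, the operator $p^{-n(r+1)}U$ has finite rank, and its non-zero eigenvalues are eigenvalues of $U$ on vectors of $J_1^{\ord}$ with $H$-character $t_1^{a-1}t_2^b$. By Proposition \ref{prop:block} and \eqref{eq:H}, such vectors exist only if $\bar\delta_2=\omega^{na}$ on $\bZ_p^\times$, and the eigenvalue is then $\bar\delta_2(p)$. Since $\bar\delta_1\neq\bar\delta_2$, the value $\bar\delta_1(p)$ does not occur. This proves the claim.

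By Lemma \ref{lem:numerics}(i) and \eqref{eq:hecke}, $\mu$ is a simple eigenvalue of $U$ on the fiber of $\cS_\sigma^{\mathrm{cl}}$ at every point of $\cO\br{x}$. Hence
\[
\cS_\sigma[1/p]=\cO\br{x}[1/p]\,v\oplus\cS',
\]
where $Uv=\mu v$, the ring $E$ acts on $v$ through $o$, and $U-\mu$ is invertible on $\cS'$.

The modules $\mathcal{A}_\sigma$ and $\mathcal{A}_{\sigma'}$ agree modulo $p^i$. So we may identify $\cS_{\sigma'}$ with $\cS_\sigma$ in such a way that the actions of $E$ and $U$ agree modulo $p^i$. By the contraction principle, the perturbed operator $U$ has an eigenvector $v'\in v+\cS'$ with eigenvalue $\mu'$, which spans its eigenspace, and $(v',\mu')\to(v,\mu)$ as $i\to\infty$. Thus $E$ acts on $v'$ by a character close to $o$. If $b'>b$, then $\mu'$ has smaller slope than $U$ has on $\cS_{\sigma'}/\cS_{\sigma'}^{\mathrm{cl}}$, so $v'$ is classical. For $b'$ large, each specialization of $v'$ generates an irreducible unramified principal series, on which $\hT=\mu'+p^{n(b'-a')}\psi(p)/\mu'$. This defines $o'$.
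\end{proof}

\section{Global deformations and completed cohomology}

In this section we construct the hypersurfaces of $\Spec R$ mentioned in the introduction, and we locate their crystalline points in the completed cohomology of a global cover.

\subsection{Global hypersurfaces}
Let $F_0$ be an abelian CM field containing $\mu_n$ in which $p$ splits completely.

\begin{lem}\label{lem:globalize}
There are a totally real field $F^+\supset F_0^+$ in which $p$ splits completely, and a totally odd modular representation $\bar\rho\colon\sG_{F^+}\to\GL_2(k)$, with the following properties. It is unramified outside $p$, it restricts to $\bar\rho_p$ at each place above $p$, and its image contains $\SL_2(k)$.
\end{lem}

\begin{proof}
By \cite[Proposition 3.2]{Cal}, a finite group with prescribed decomposition groups at $p$ and $\infty$ is a Galois group over some field in which these places split completely. This gives a totally odd surjection onto $\GL_2(k)$ with the required restrictions at $p$. By \cite[Corollary 1.7]{Tay02}, it becomes modular over a totally real Galois extension in which the places above $p$ split completely. The new image is normal in $\GL_2(k)$ and contains a non-trivial unipotent element, so it contains $\SL_2(k)$. Finally, we make a solvable totally real base change, split at $p$, which adjoins $F_0^+$ and removes the ramification outside $p$. The image still contains the perfect group $\SL_2(k)$.
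\end{proof}

Put $F=F^+F_0$ and $d=[F^+:\bQ]$. Fix a place $v\mid p$ of $F^+$ and an ordinary weight $\sigma_0$. Let $\Psi$ be the product of $\varepsilon^{nw}$ and the Teichm\"uller lift of $\omega^{-nw}\det\bar\rho$. Put $\cO_m=\cO[\mu_{p^m}]$ and $e_m=[\cO_m:\cO]$.

\begin{prop}\label{prop:hyper}
For each $m\geq1$ there is a quotient $S_m=R/(h_m)$ which is an $\cO_m$-algebra with $S_m=\cO_m\br{y,c}$, together with a lift $\rho_m\colon\sG_{F^+}\to\GL_2(S_m)$ of $\bar\rho$ with determinant $\Psi$, such that:
\begin{enumerate}
\item[{\rm(i)}] at $v$, the representation $\rho_m$ is classified by $R\to S_m$;
\item[{\rm(ii)}] at the other places above $p$, it is classified by a map from the ordinary factor $\cO\br{x}$ of $R_{\sigma_0}$;
\item[{\rm(iii)}] it is unramified almost everywhere, and at the places not above $p$ inertia acts unipotently or through two characters of $p$-power order.
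\end{enumerate}
\end{prop}

\begin{proof}
First impose condition (ii) at all places above $p$, including $v$. This condition is smooth of relative dimension one. By the Greenberg--Wiles formula, the Selmer group of $\ad^0\bar\rho$ and its dual have the same dimension.

We kill both groups by Ramakrishna's method \cite{Ram}, \cite[\S1]{Tay03}. Suppose they contain non-zero classes $f$ and $f^*$. There is $g\in\sG_{F^+}$ with $\omega(g)=2$ such that the eigenvalues of $\bar\rho(g)$ have ratio $2$. Indeed, $\det\bar\rho$ takes values in $\bF_p^\times\subset k^{\times2}$ on inertia at $p$, and $\bar\rho(\sG_{F^+(\mu_p)})\supset\SL_2(k)$. We have $H^1(\SL_2(k),\ad^0)=0$, and $\ad^0$ is absolutely irreducible. So on the kernel of $(\bar\rho,\omega)$, the values of $f$ span $\ad^0$, and the same holds for $f^*$. Two cosets of subgroups of index at least $p$ cannot cover this kernel. By Chebotarev's theorem there is thus a place whose Frobenius has the same image as $g$, and at which both classes are non-zero. We impose the Steinberg condition there. It is smooth, inertia acts unipotently, and the dimensions of both groups drop by one. We repeat this until both vanish.

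With the zero condition at $v$, the dual Selmer group is now a line. Choose a Taylor--Wiles place $q$, of norm $1$ modulo $p^m$, at which this line restricts non-trivially. With the zero condition at $v$ and no condition at $q$, both groups vanish again. Hence $R$ surjects onto the global deformation ring $R_q$ with no condition at $v$ and $q$.

At $q$, the universal deformation is a sum of two characters. This makes $R_q$ an algebra over $\cO[\Delta]$, where $\Delta$ is cyclic of $p$-power order at least $p^m$. Choose a surjection $\cO[\Delta]\to\cO_m$ coming from a character, and put $S_m=R_q\otimes_{\cO[\Delta]}\cO_m$. This ring represents a deformation problem over $\cO_m$ with smooth local conditions, whose tangent space at $q$ is the unramified one. Its dual Selmer group vanishes, so $S_m$ is formally smooth over $\cO_m$. Its tangent space maps isomorphically onto the quotient of $H^1(\sG_{\bQ_p},\ad^0\bar\rho_p)$ by the ordinary line, and $y,c$ are coordinates on this quotient. So $S_m=\cO_m\br{y,c}$. The kernel of $R\to S_m$ is a prime of height one, hence principal.
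\end{proof}

\subsection{Cohomology of the global cover}
We use the following theorem of Flicker, in which induction is normalized.

\begin{thm}[{\cite[Theorem 5.3]{Fli}}]\label{thm:flicker}
Every genuine cuspidal representation $\wt\pi$ of the $n$-fold cover of $\GL_2(\mathbf{A}_F)$ corresponds, place by place, to an automorphic representation $\pi$ of $\GL_2(\mathbf{A}_F)$. A cuspidal $\pi$ arises in this way if each of its components lies in the image of the local correspondence.

Locally, the principal series attached to a character $\chi$ of $T^n$ corresponds to the one attached to $t'\mapsto\chi(t'^n)$. At a finite place, if these are reducible, then their square-integrable constituents correspond, and so do the other two.
\end{thm}

The place $v$ splits in $F$ as $\tilde{v}\tilde{v}^c$. We identify $\mu_n(F)$ with $\mu_n\subset\bQ_p^\times$ using $\tilde{v}$, and we consider $\iota$-genuine forms. Complex conjugation inverts $\mu_n(F)$, so these forms are $\iota^{-1}$-genuine at $\tilde{v}^c$.

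Fix $m$, and a level away from $v$ which is small enough in the sense of the next proof. We take the central character $z^n\mapsto(\Psi\varepsilon^{-n})(z)$ and the coefficients $\sigma_0^*$ at the places above $p$ other than $\tilde{v},\tilde{v}^c$. Let $V^i$ be the limit, over the levels at $\tilde{v}$ and $\tilde{v}^c$, of the genuine cohomology of the locally symmetric spaces with these coefficients tensored with $L/\cO$. By \cite{Eme06,HL}, $V^i$ is an admissible representation of $\wt{G}\times\wt{G}$.

Let $\mathcal{H}_i(\sigma)$ be the $\ol\bQ_p$-dual of the classical cohomology of level $K\times K$, with additional coefficients $\sigma^*\otimes\sigma^*$. The Hochschild--Serre spectral sequence reads
\begin{equation}\label{eq:HS}
\Ext^j_{\cK\times\cK}(\sigma\otimes\sigma,V^i)^\vee\otimes\ol\bQ_p\Longrightarrow\mathcal{H}_{i+j}(\sigma).
\end{equation}
It is equivariant for the operators $\hT,\hT'$ at $\tilde{v},\tilde{v}^c$, and for the spherical operators $T_u$ of $\diag(\varpi_u^n,1)$ at the good places $u$. To a point $\mathfrak{s}$ of $S_m$ we attach the system of eigenvalues $T_u\mapsto q_u^n\,\mathfrak{s}(\tr\rho_m(\operatorname{Frob}_u))$, where $q_u$ is the norm of $u$.

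\begin{lem}\label{lem:classical}
The generalized $\mathfrak{s}$-eigenspace of $\mathcal{H}_*(\sigma)$ is non-zero if and only if $\mathfrak{s}=\rho_{\sigma,\lambda}$ for some $\lambda\in\sR_\sigma$. In this case its lowest non-zero degree is $d$, and $\hT$ and $\hT'$ act on it by the scalar $\lambda$.
\end{lem}

\begin{proof}
Let $\rho$ be the specialization of $\rho_m$ at $\mathfrak{s}$. Consider an eigensystem which occurs in the boundary cohomology, in the residual spectrum, or in a cuspidal $\wt\pi$ with non-cuspidal lift. The ratios of its Satake parameters are given by an algebraic Hecke character. This cannot happen for $\mathfrak{s}$, because $\ad^0\rho|_{\sG_F}$ is irreducible. So the eigenspace is a sum of contributions of cuspidal representations $\wt\pi$ with cuspidal lift $\pi$. At each of the $d$ complex places, $\wt\pi$ is a tempered principal series up to twist, and has cohomology in degrees $1$ and $2$.

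Such a $\pi$ is invariant under $\operatorname{Gal}(F/F^+)$ by strong multiplicity one. So $\pi\otimes|\det|^{n/2}$ is the base change of the representation of a Hilbert modular form, whose Galois representation agrees with $\rho$ on $\sG_F$. The correspondence multiplies infinitesimal characters by $n$, and $\pi$ is unramified above $v$. By local-global compatibility \cite[Theorem 2.1.1]{BLGGT}, $\rho$ is crystalline at $v$ with weights $na,nb$, and both $\hT$ and $\hT'$ act by $p^{n(b-1)}\cdot p^n\tr\varphi=\lambda$.

Conversely, suppose $\mathfrak{s}=\rho_{\sigma,\lambda}$. Then $\rho$ is crystalline with distinct weights at all places above $p$. The prime $p$ splits completely, $\bar\rho$ is modular, and $\bar\rho|_{\sG_{F^+(\mu_p)}}$ is absolutely irreducible. Under these hypotheses $\rho$ is modular, by \cite[Theorem 2.2.18]{Kis} and \cite[Theorem 6.3]{HT}. Let $\pi$ be the twist by $|\det|^{-n/2}$ of its base change to $F$.

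By Proposition \ref{prop:hyper}, each finite component of $\pi$ is a constituent of a principal series whose characters have $p$-power order on units. They are therefore trivial on $\mu_n$. The characters at infinity are trivial on $\mu_n$ because the Hodge--Tate weights are multiples of $n$. By Theorem \ref{thm:flicker}, $\pi$ is the lift of a cuspidal $\wt\pi$, which has cohomology with the given coefficients. The inducing characters of $\wt\pi$ have conductor bounded in terms of $\rho_m$. So a single level away from $v$ works for all $\sigma$ and $\mathfrak{s}$.
\end{proof}

For an admissible representation $V$ of $\wt{G}\times\wt{G}$ with the above central characters, put
\[
\cM(V)=\Hom_{\wt{G}\times\wt{G}}(Q_1\ctens Q_1',V^\vee).
\]
This is an exact functor to compact $E\ctens E'$-modules. We use the formal facts that completed tensor products of projective objects are projective generators for the product group, and that its category decomposes according to pairs of blocks; cf.\ \cite[Appendix B]{GN}.

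\begin{lem}\label{lem:product}
\begin{enumerate}
\item[{\rm(i)}] The module $\cM(V)$ is finitely generated over $\cO\br{y,c,y',c'}$.
\item[{\rm(ii)}] For $\lambda\in\sE_\sigma^{\no}$, the generalized $(\lambda,\lambda)$-eigenspaces of $(\hT,\hT')$ in
\[
\Ext^j_{\cK\times\cK}(\sigma\otimes\sigma,V)^\vee\otimes\ol\bQ_p\quad\text{and}\quad\Tor_j^{E\ctens E'}\bigl(\cM(V),M(\sigma)\ctens M'(\sigma)\bigr)\otimes\ol\bQ_p
\]
are naturally isomorphic.
\end{enumerate}
\end{lem}

\begin{proof}
(i) By Nakayama's lemma, we may assume that $V$ belongs to $\mathfrak{B}\times\mathfrak{B}'$ and is killed by $(p,y,c,y',c')$. We must show that $V$ has finite length. By Proposition \ref{prop:block}, $V$ has a finite filtration whose graded pieces embed in parabolic inductions. Parabolic induction is exact and fully faithful, and it preserves irreducibility. So each piece is itself induced from a representation of $\wt{T}\times\wt{T}$. The group $T_1\times T_1$ acts trivially on the latter, since $p,y,y'$ kill it. By admissibility it is finite dimensional.

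(ii) Both spaces are finite dimensional. Choose a projective resolution of $V^\vee$ and decompose it according to blocks. On the summands outside $\mathfrak{B}\times\mathfrak{B}'$, one of $\hT-\lambda$ and $\hT'-\lambda$ is invertible up to bounded $p$-power torsion. This follows from Proposition \ref{prop:center}(iii) and the remark after Proposition \ref{prop:BB}; note that $\sE_\sigma'=\sE_\sigma$ by Lemma \ref{lem:dual}.

On the remaining summand, we use the natural map
\[
\cM(V)\ctens_{E\ctens E'}\bigl(M(\sigma)\ctens M'(\sigma)\bigr)\to\Hom_{\cK\times\cK}(\sigma\otimes\sigma,V)^\vee .
\]
For $V^\vee=Q_i\ctens Q_l'$, the module $\cM(V)$ is free of rank one. By Lemma \ref{lem:numerics}(iii), the map is then bijective on the non-ordinary parts, up to bounded $p$-power torsion. Passing to homology gives the assertion.
\end{proof}

\section{The $p$-adic Shimura correspondence}

We first construct the correspondence on each global hypersurface, and then pass to the limit.

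\subsection{The correspondence on a hypersurface}

\begin{prop}\label{prop:theta}
For each $m$ there are an element $h_m'\in E$ and an isomorphism $\theta_m\colon R/(h_m)\to E/(h_m')$ compatible with $R/(c)=E/(c)$, with the following property. For every $\sigma$, the zeros of $h_m$ on $\sR_\sigma^{\no}$ and those of $h_m'$ on $\sE_\sigma^{\no}$ are simple and form the same set, and $\rho_{\sigma,\lambda}=z_{\sigma,\lambda}\circ\theta_m$ for each such zero $\lambda$.
\end{prop}

\begin{proof}
Write $S=S_m$. Call a point of $E\ctens S$ \emph{matching of weight $\sigma$} if it equals $(z_{\sigma,\lambda},\rho_{\sigma,\lambda})$ for some $\lambda\in\sE_\sigma^{\no}\cap\sR_\sigma^{\no}$. Let $A$ be the reduced quotient of $E\ctens S$ which defines the Zariski closure of all matching points.

\emph{Step 1: finiteness and classicality.} Let $\lambda\in\sE_\sigma^{\no}$, put $z=z_{\sigma,\lambda}$, and let $\mathfrak{s}$ be a point of $S$. Let $\cM_i$ be the completion of $\cM(V^i)$ at the point given by $z$, by $z\circ\kappa$ and by the eigensystem of $\mathfrak{s}$. Suppose that $i$ is minimal with $\cM_i\neq0$. By \eqref{eq:HS} and Lemma \ref{lem:product}(ii), the $(\mathfrak{s},\lambda,\lambda)$-part of $\mathcal{H}_*(\sigma)$ vanishes in degrees below $i$, and in degree $i$ it equals
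\begin{equation}\label{eq:bottom}
\cM_i\otimes_{E\ctens E'}\bigl(\widehat{E}_{\sigma,\lambda}\ctens\widehat{E}'_{\sigma,\lambda}\bigr).
\end{equation}
This is non-zero by Nakayama's lemma. If all $\cM_i$ vanish, then so does that part of $\mathcal{H}_*(\sigma)$. By Lemma \ref{lem:classical}, we conclude that $\cM_d\neq0$ if and only if $\lambda\in\sR_\sigma$ and $\mathfrak{s}=\rho_{\sigma,\lambda}$.

In this case \eqref{eq:bottom} is killed by $\hT-\lambda$ and $\hT'-\lambda$. Reducing $\cM_d$ modulo the maximal ideal, we see that $\widehat{E}_z\to\widehat{E}_{\sigma,\lambda}$ is surjective, and likewise for $E'$. Let $\mathfrak{j}$ and $\mathfrak{j}'$ be the kernels. Then
\begin{equation}\label{eq:semisimple}
\fm_z\cM_d\subset(\mathfrak{j},\mathfrak{j}')\cM_d .
\end{equation}

Let $\mathbf{T}$ be the $E\ctens E'$-algebra generated by the $T_u$ on $\cM(V^d)$. It is finite over $\cO\br{y,c,y',c'}$ by Lemma \ref{lem:product}(i). We have just seen that every matching point is a point of $\mathbf{T}$. The ring $S$ is topologically generated by the traces of the $\operatorname{Frob}_u$, because $R$ is generated by traces and $v$ splits in $F$. So we get a surjection $\mathbf{T}\to A$, given on $E'$ by $\kappa$. By Lemma \ref{lem:dual}, $A$ is finite over $\Lambda$. Applying the determinant trick to \eqref{eq:semisimple}, and using $\kappa(\mathfrak{j}')\subset\mathfrak{j}$, we also obtain:
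\begin{enumerate}
\item[$(\ast)$] If $(z,\mathfrak{s})$ is a point of $A$ and $z=z_{\sigma,\lambda}$ with $\lambda\in\sE_\sigma^{\no}$, then $\mathfrak{s}=\rho_{\sigma,\lambda}$. Moreover $\widehat{E}_{\sigma,\lambda}=\widehat{E}_z/\mathfrak{j}$, and $\fm_z$ is integral over $\mathfrak{j}$ in the completed local ring of $A$ at this point.
\end{enumerate}

\emph{Step 2: choice of a component.} The identification $E/(c)=R/(c)$ makes $S/(c)=\cO_m\br{y}$ a quotient of $E\ctens S$. We claim that $\Spec S/(c)$ lies on a three-dimensional component of $\Spec A$.

Let $Y_0$ be the union of the three-dimensional components, and let $Y_1$ be the union of the others. By Lemma \ref{lem:fu}, there is an integer $C$ such that, in any given weight, at most $C$ values of $\lambda$ give matching points on $Y_1$.

For an ordinary weight $\sigma=\sigma_{a,b}$, choose a point $\xi_\sigma$ of $S/(c)$ with $1+y=(1+p)^{na}$, and let $x_0$ be its $x$-coordinate. Apply Lemma \ref{lem:family} to $\wt{G}$ and to $G$. For $\sigma'$ close to $\sigma$ we obtain maps $o_E'$ and $o_R'$. The series $o_R'(h_m)$ has a zero $x_1$ near $x_0$. Since $\delta_1(p)=[\bar\delta_1(p)]+x$, there is an $x_2$ near $x_1$ with $o_E'(\hT)(x_2)=o_R'(\hT)(x_1)$. This gives a matching point of weight $\sigma'$ with $\val(\lambda)=n(b-a)$, which tends to $\xi_\sigma$ as $\sigma'$ tends to $\sigma$. If $\xi_\sigma\notin Y_0$, then this point lies on $Y_1$ for all $\sigma'$ close enough to $\sigma$.

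Suppose that $\xi_\sigma\notin Y_0$ for almost all ordinary $\sigma$. Choose such weights $\sigma_1,\dots,\sigma_{C+2}$ in turn, each close enough to all the previous ones. Then $Y_1$ contains matching points of weight $\sigma_{C+2}$ with $C+1$ distinct values of $\val(\lambda)$, a contradiction. So one component $\Spec A_0$ of $Y_0$ contains infinitely many $\xi_\sigma$. These are Zariski dense in $\Spec S/(c)$, which proves the claim.

\emph{Step 3: $A_0=\cO_m\br{y,c}$, with $y,c\in E$.} The kernel of $E\to A_0$ is generated by a distinguished polynomial $h'\in\Lambda[x]$, say of degree $e'$. The matching points on $\Spec A_0$ are dense. By $(\ast)$, each of them is the only point above its image in $\Spec E$. So $E/(h')\to A_0$ is finite and birational.

We count the zeros of $h'$ on $\sE_\sigma^{\no}$. Since $y$ and $c$ are nilpotent on $M(\sigma)/p$, their number with multiplicity is $e'$ times the rank of $M(\sigma)^{\no}$. At such a zero, $(\ast)$ applies to every point of $A_0$ above $z$. Hence $\mathfrak{j}$ is a reduction of the maximal ideal of the two-dimensional Cohen--Macaulay ring $\widehat{E}_z/(h')$. As $\mathfrak{j}$ has two generators, the order of the zero equals the multiplicity of this ring. That multiplicity is at most $e'$, and it is $1$ outside the singular locus. By Lemma \ref{lem:fu}, the singular locus contains $O(1)$ of the zeros.

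By $(\ast)$, every zero of $h'$ on $\sE_\sigma^{\no}$ is also a zero of $h_m$ on $\sR_\sigma^{\no}$. Up to a unit, $h_m$ is a distinguished polynomial of degree $e_m$. So Lemma \ref{lem:numerics}(ii) and Remark \ref{rem:match} give
\[
e'\,\frac{2n(b-a)}{p^2-1}\leq e_m\,\frac{2n(b-a)}{p^2-1}+O(1).
\]
Therefore $e'\leq e_m$. On the other hand, $A_0$ has rank $e'$ over $\Lambda$, and it contains the normal domain $\cO_m\otimes_{\cO}\Lambda$ of rank $e_m$. Hence $e'=e_m$ and $A_0=\cO_m\br{y,c}$.

\emph{Step 4: the map $\theta\colon S\to A_0$ is bijective.} The surjection $A_0\to S/(c)$ of Step 2 induces an isomorphism $A_0/(c)\cong S/(c)$, since both rings are two-dimensional domains. So $E\to A_0$ is surjective modulo $c$, and hence $A_0=E/(h')$. This ring is regular, so all zeros of $h'$ on $\sE_\sigma^{\no}$ are simple. Also $\theta$ is surjective modulo $c$, and $\theta(c)=gc$ for some $g\in A_0$.

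By Lemma \ref{lem:numerics}(iii), the two maps between $M_1(\sigma)^{\no}$ and $M_2(\sigma)^{\no}$ are injective, and $M(\sigma)^{\no}/c$ is an extension of $C_1\br{x}$ by $C_2\br{x}$. So $M(\sigma)^{\no}/(h',c)$ has length $e_m\nu$, where $\nu=\nu_1(\sigma)+\nu_2(\sigma)$. This length is also the valuation of the determinant of $c$ on the free $\cO$-module $M(\sigma)^{\no}/h'$. The same computation applies to $G$ and $h_m$, and by Remark \ref{rem:match} it gives the same number. Let $m_\lambda$ be the order of a zero $\lambda$ of $h_m$ on $\sR_\sigma^{\no}$. We get
\[
e_m\nu=\sum_{h'(\lambda)=0}\val z_{\sigma,\lambda}(c)\leq\sum_{h'(\lambda)=0}\val z_{\sigma,\lambda}(gc)\leq\sum_{h_m(\lambda)=0}m_\lambda\val\rho_{\sigma,\lambda}(c)=e_m\nu .
\]
All terms are positive and finite, and both inequalities must be equalities. For $b-a$ large the sums are non-empty, so the first equality shows that $g$ is a unit. Thus $\theta$ is surjective, hence bijective. The second equality shows, for every $\sigma$, that each zero of $h_m$ is simple and is a zero of $h'$. We take $h_m'=h'$ and $\theta_m=\theta$.
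\end{proof}

In $\cO_m\br{y,c}$, the element $p$ lies in the $e_m$-th power of the maximal ideal. After multiplying by a unit, we may therefore assume that
\begin{equation}\label{eq:h}
h_m\in p+\fm_R^{e_m},\qquad h_m\equiv x^{e_m}\cdot(\text{unit})\pmod{(p,y,c)}.
\end{equation}
We normalize $h_m'\in E$ in the same way.

\subsection{Gluing}

\begin{lem}\label{lem:curves}
For every $\sigma$ there is an isomorphism $R_\sigma[1/p]\cong E_\sigma[1/p]$ preserving $\hT$. In particular $\sR_\sigma=\sE_\sigma$.
\end{lem}

\begin{proof}
The ordinary factors are identified by Lemma \ref{lem:numerics}(i). For the others, put
\[
W=\bigl(E_\sigma^{\no}\ctens R_\sigma^{\no}\bigr)/(\hT\otimes1-1\otimes\hT).
\]
By Proposition \ref{prop:center}(ii), the points of $W$ form the set $\sE_\sigma^{\no}\cap\sR_\sigma^{\no}$, and both projections induce isomorphisms on completed local rings. Let $W_0$ be the normalization of an $\cO$-flat irreducible component of $W$. It is a complete local normal domain of dimension two. Write $x_E,x_R\in W_0$ for the images of the two coordinates $x$.

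Let $\mathfrak{q}\subset W_0$ be a prime of height one containing $p$. It contains $\hT$ and both copies of $y$ and $c$, so it cannot contain both $x_E$ and $x_R$. Let $m$ be large. By \eqref{eq:h}, if $x_R\in\mathfrak{q}$, then $h_m/p\equiv1$ at $\mathfrak{q}$. If $x_R\notin\mathfrak{q}$, then $h_m$ is congruent modulo $\mathfrak q$ to $x_R^{e_m}$ times a unit. The same holds for $h_m'$ and $x_E$. Together with Proposition \ref{prop:theta}, this shows that
\[
\frac{h_m\,h'_{m+1}}{h'_m\,h_{m+1}}
\]
has trivial divisor, so it is a unit of $W_0$. If $\mathfrak{q}$ contained one of $x_E$ and $x_R$, then this unit would reduce modulo $\mathfrak{q}$ to a unit times a non-zero power of the other, which is impossible. So $\mathfrak{q}$ contains neither. It follows that $W_0$ is finite over $\cO\br{x_E}$ and over $\cO\br{x_R}$.

Both projections from $\Spec W[1/p]$ are thus open and closed immersions. Every component of $\Spec E_\sigma^{\no}[1/p]$ contains a zero of $h_1'$, and every component of $\Spec R_\sigma^{\no}[1/p]$ contains a zero of $h_1$. By Proposition \ref{prop:theta}, both projections are surjective.
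\end{proof}

\begin{thm}\label{thm:main}
There is a unique isomorphism of $\cO$-algebras $\Sh\colon R\to E$ such that
\[
z_{\sigma,\lambda}\circ\Sh=\rho_{\sigma,\lambda}
\]
for all algebraic weights $\sigma$ and all $\lambda\in\sE_\sigma=\sR_\sigma$. It induces the given identification $R/(c)=E/(c)$. The block $\mathfrak{B}$ is $R$-linearly equivalent to the block of $G$ attached to $\bar\delta_1\oplus\bar\delta_2$.
\end{thm}

\begin{proof}
Uniqueness holds because the points $z_{\sigma,\lambda}$ are Zariski dense, by \eqref{eq:capture}.

Let $f\in R$. By Lemma \ref{lem:curves} it defines an element of each $E_\sigma[1/p]$. So it acts on each module $Q_\Sigma[1/p]$ of \eqref{eq:capture}, commuting with $E$. Choose a lift $f_m\in E$ of $\theta_m(f)$. By Proposition \ref{prop:theta},
\begin{equation}\label{eq:cong}
(f-f_m)Q_\Sigma[1/p]\subset h_m'Q_\Sigma[1/p].
\end{equation}
The module $Q_\Sigma$ is finite free over $\cO\br{x}$, and $h_m'$ is injective on $Q_\Sigma/p$. Hence $Q_\Sigma/h_m'$ is $p$-torsion free.

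We claim that $f$ preserves $Q_\Sigma$. Let $q\in Q_\Sigma$, and suppose that $p^jfq\in Q_\Sigma$ for some $j\geq1$. By \eqref{eq:cong}, we have $p^j(f-f_m)q\in h_m'Q_\Sigma$. So by \eqref{eq:h},
\[
p^jfq\in pQ_\Sigma+\fm_E^{e_m}Q_\Sigma\quad\text{for all }m .
\]
Krull's theorem gives $p^{j-1}fq\in Q_\Sigma$, and the claim follows by induction.

In the limit, $f$ defines a continuous $E$-linear endomorphism of $Q^0$, which is congruent to the scalar $f_m$ modulo $h_m'$ for every $m$. The module $Q^0$ is non-zero and topologically free over $E$. Moreover $\bigcap_m(h_m')=0$, since the $h_m'$ are pairwise non-associate primes. So the matrix of $f$ is scalar, and we call this scalar $\Sh(f)$.

The map $\Sh$ is a homomorphism of $\cO$-algebras which lifts every $\theta_m$, and it has the required values at the points $z_{\sigma,\lambda}$. Since $h_m'\in(p)+\fm_E^2$, it is surjective. As $R$ and $E$ are domains of the same dimension, it is bijective. It induces the given identification modulo $c$, because $\bigcap_m(c,h_m')=(c)$. Finally, by Proposition \ref{prop:center}(i) and Theorem \ref{thm:linear}, both blocks are anti-equivalent to the category of compact modules over $\begin{mat}R&R\\cR&R\end{mat}$.
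\end{proof}

The space $\Hom_K(\sigma,\Pi_z)$ is dual to $M(\sigma)\otimes_{E,z}L'$. In view of Theorem \ref{thm:linear}, this gives the formulation of the theorem in the introduction.

\subsection{Banach space representations}
An absolutely irreducible $\rho\colon\sG_{\bQ_p}\to\GL_2(L')$ with $\det\rho=\psi$ and $\bar\rho^{\mathrm{ss}}=\bar\delta_1\oplus\bar\delta_2$ is the same thing as an $\cO'$-point of $R$ at which $c\neq0$. Let $z$ be the corresponding point of $E$, and put $\wt\Pi(\rho)=\Pi_z$.

\begin{cor}\label{cor:banach}
\begin{enumerate}
\item[{\rm(i)}] The representations $\wt\Pi(\rho)$ are admissible, absolutely irreducible and pairwise non-isomorphic. Their reductions have semisimplification $\pi_1\oplus\pi_2$.
\item[{\rm(ii)}] Let $\Pi$ be an absolutely irreducible admissible unitary $L'$-Banach space representation of $\wt{G}$ with central character $\iota\boxtimes\zeta$, whose reduction has $\pi_1$ or $\pi_2$ as a constituent. Then $\Pi$ is a unitary principal series or one of the $\wt\Pi(\rho)$.
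\item[{\rm(iii)}] If $\rho$ is crystalline with Hodge--Tate weights $na,nb$, where $b-a\geq2$, and $\lambda=p^{nb}\tr\varphi$, then $\wt\Pi(\rho)$ is the universal unitary completion of $\sigma_{a,b}\otimes\pi_\lambda$.
\end{enumerate}
\end{cor}

\begin{proof}
By Proposition \ref{prop:center}(i), the module $Q_1\otimes_{E,z}\cO'$ is torsion free, and its reduction contains each $\pi_i^\vee$ once. A non-zero proper closed subrepresentation of $\Pi_z$ would have only one of the $\pi_i$ in its reduction, so $c$ would kill it. This is impossible if $z(c)\neq0$. The center of the block acts on $\Pi_z$ through $z$, so $\Pi_z$ determines $z$. This proves (i).

In (ii), let $\Pi^d$ be the compact dual of a unit ball of $\Pi$. By \cite[Proposition 4.18]{Pas13}, which holds for any $p$-adic Lie group, $\Hom(Q_1\oplus Q_2,\Pi^d)[1/p]$ is a simple module over $\End(Q_1\oplus Q_2)\otimes L'$. This algebra is finite over $E[1/p]$. So the module is finite dimensional, and $E$ acts on $\Pi$ through a point $z$. Hence $\Pi$ embeds in the Banach space attached to $Q_i\otimes_{E,z}\cO'$ for some $i$. If $z(c)\neq0$, this space is $\Pi_z$. If $z(c)=0$, then by Proposition \ref{prop:block} it is an extension of two unitary principal series, and these are irreducible because their reductions are.

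In (iii), $\lambda$ is not a unit, since $\rho$ is irreducible. By Theorem \ref{thm:main} there is a non-zero map from the universal completion to $\wt\Pi(\rho)$. The source is admissible with reduction of length two, by Proposition \ref{prop:center}(iii). So the map is an isomorphism by (i).
\end{proof}

\begin{remark}\label{rem:finite}
After extending scalars, every absolutely irreducible genuine mod-$p$ representation is a quotient of $\cInd\sigma/(\hT-\lambda)$ for a Serre weight $\sigma$ of dimension greater than one. If $\lambda\neq0$, it is a principal series, by \eqref{eq:T} and the proof of Lemma \ref{lem:PS}(ii). If $\lambda=0$, Proposition \ref{prop:finite} leaves finitely many possibilities with a given central character. There are also only finitely many principal series with a given central character and $\bar\delta_1=\bar\delta_2$. So Theorem \ref{thm:main} describes all but finitely many blocks with a given central character.
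\end{remark}

\end{document}
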